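\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}{Question}

\newcommand{\Hom}{\textnormal{Hom}}
\newcommand{\im}{\textnormal{im}\,}
\newcommand{\rk}{\textnormal{rk}\,}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\mcal}[1]{\mathcal{#1}}
\newcommand{\gen}[1]{\langle #1\rangle}
\renewcommand{\phi}{\varphi}

\title{Ziegler spectra and decidability for string algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that, over an arbitrary string algebra, every indecomposable pure-injective module generates the same definable subcategory as a string module or a band module, possibly infinite-dimensional. We deduce that the theory of modules over a special biserial algebra over a recursive algebraically closed field is decidable, as conjectured by Prest. This covers the Gelfand--Ponomarev algebras and the modular group algebras of dihedral $2$-groups. To do this we construct an interpretation functor whose image contains an ultrapower of every module. Our methods also show that the Hom order on finite-dimensional modules differs from virtual degeneration.
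\end{abstract}

\maketitle

Prest conjectured that a finite-dimensional algebra over a suitably recursive field has decidable theory of modules exactly when it is tame; see \cite[Chapter 17]{MTM}. Undecidability holds for finitely controlled wild algebras \cite{GregoryPrest}. Decidability has been proved for the four subspace problem \cite{Baur}, for path algebras of extended Dynkin quivers \cite[Chapter 17]{MTM} and for tubular algebras \cite{Tubular}. All these tame algebras have polynomial growth. Our aim is to prove the conjecture for string algebras, and hence for special biserial algebras. As far as we know it was open for every non-domestic string algebra.

The difficulty lies in the Ziegler spectrum. For domestic string algebras, Prest and Puninski \cite{PP} showed that Ringel's list \cite{Ringel} of indecomposable pure-injectives is complete, and the topology is studied in \cite{LPP}. In the non-domestic case superdecomposable pure-injectives occur \cite{Puninski} and no list is available; see \cite{Harland} and \cite{Sardar} for work on this case. We show that a list is nevertheless available up to topological indistinguishability.

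Our approach comes from Gregory's computation of the Ziegler closures of ray and coray tubes \cite{Tubes}. There, the modules in a tube are reached by an interpretation functor from the modules over an auxiliary ring. Every point of the closure is then a direct summand of a module in the image, and the calculation moves to the auxiliary ring. We apply this idea to the whole module category of a string algebra. Our auxiliary ring is generated by the locally constant functions on the space of strings together with the shifts, and we call its modules split. Passing to a direct summand may close pp-pairs, so for decidability we need more than summands. In section \ref{split} we show that every module has a split ultrapower.

In section \ref{maps} we study the maps between finite-dimensional modules which factor through a split module. In section \ref{closures} we use this to describe the closure of each point of the Ziegler spectrum (Theorem \ref{main}).

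Section \ref{degenerations} contains an application to module varieties. Riedtmann \cite{Riedtmann} proved that the Hom order and virtual degeneration agree for representation-finite algebras. We show that they do not agree in general (Theorem \ref{virtual}); see \cite{Smalo} for a discussion of this problem. In the last section we prove decidability (Theorem \ref{decidable}) and state some questions.

Throughout, $k$ is a field, algebras are finite-dimensional over $k$ unless stated otherwise, and modules are left modules. We write $(-)^*$ for the $k$-dual.

\section{Preliminaries}

We refer to \cite{PSL} for pp-formulas, free realisations, the duality $D$ and the Ziegler spectrum. A pp-pair $\phi/\psi$ is \textbf{closed} on a module $N$ if $\phi(N)=\psi(N)$, and \textbf{open} otherwise. The definable subcategory $\gen{\mcal{X}}$ generated by a class $\mcal{X}$ consists of the modules closing every pair which is closed on all members of $\mcal{X}$. A \textbf{point} is an indecomposable pure-injective module. We will use two results of Ziegler \cite{Ziegler}; see also \cite[Section 5.1]{PSL}.
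\begin{enumerate}
\item Every definable subcategory is generated by its points.
\item A point of $\gen{\mcal{X}_1\cup\dots\cup\mcal{X}_n}$ belongs to some $\gen{\mcal{X}_i}$.
\end{enumerate}

For finite-dimensional modules $X$ and $Y$, let $[\mcal{X}](X,Y)$ be the span of the maps $X\to Y$ which factor through a member of $\mcal{X}$. The next lemma is a form of Krause's correspondence between definable subcategories and ideals \cite{KrauseMem}.

\begin{lemma}\label{test}
\begin{enumerate}
\item For each pp-pair $\phi/\psi$ there are finite-dimensional modules $X,Y$ and a linear form $\xi$ on $\Hom(X,Y)$ such that, for every $N$, the dimension of $\phi(N)/\psi(N)$ is the rank of the bilinear form
\[\Hom(X,N)\times\Hom(N,Y)\to k,\qquad (h,g)\mapsto \xi(gh).\]
Here all infinite values are identified.
\item $N\in\gen{\mcal{X}}$ if and only if $[N](X,Y)\subseteq[\mcal{X}](X,Y)$ for all finite-dimensional indecomposable $X,Y$.
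\end{enumerate}
\end{lemma}
\begin{proof}
Take free realisations $(X,\bar x)$ of $\phi$ and $(Z,\bar z)$ of $D\psi$. Put $Y=Z^*$ and $\xi(f)=\sum_i f(x_i)(z_i)$. Then $\phi(N)=\{h(\bar x)\mid h\in\Hom(X,N)\}$. By Herzog's criterion \cite{Herzog}, $\bar n\in\psi(N)$ if and only if $\sum_i z_i\otimes n_i=0$ in $Z\otimes N$. Since $(Z\otimes N)^*=\Hom(N,Y)$, this proves (1).

Conversely, any linear form on a space $\Hom(X,Y)$ has the above shape for some tuples $\bar x$ in $X$ and $\bar z$ in $Y^*$. If $\phi$ and $D\psi$ generate their pp-types, then the form vanishes on $[N](X,Y)$ exactly when $\phi/(\phi\wedge\psi)$ is closed on $N$. This gives (2) with $X,Y$ arbitrary, and by additivity indecomposables suffice.
\end{proof}

From now on $A=kQ/I$ is a \textbf{string algebra}. Thus $I$ is an admissible ideal generated by paths, at most two arrows start and at most two end at each vertex, and each arrow has at most one non-zero continuation at either end. Using the sign functions of \cite{BR}, we give each vertex two \textbf{sides}, $+$ and $-$, and attach each end of each arrow to a side. This is done so that at most one arrow ends and at most one arrow starts at a given side, and their composite lies in $I$ when both exist.

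A \textbf{letter} is an arrow $a$ or its formal inverse $a^{-1}$. A \textbf{string} is a finite, one-sided infinite or two-sided infinite sequence of letters such that each letter starts at the side opposite to the one where its predecessor ends, and neither a path in $I$ nor the inverse of such a path occurs. We view a string as a line whose nodes, called \textbf{positions}, are labelled by vertices and whose edges are labelled by arrows. In particular we identify a string with its inverse. Each vertex gives a string with one position.

At each side of a position we read a \textbf{symbol}. This is the letter by which the string leaves through that side, or $\ast$ if the string stops there. At most three symbols can occur at a given side, and we order them by
\[\text{arrow}\ <\ \ast\ <\ \text{inverse arrow}.\]

Let $\Omega$ be the set of strings with a chosen base position, numbered $0$. An element $w\in\Omega$ is determined by its base vertex and the sequences of symbols $w_+$ and $w_-$ read outwards from the base. We write $w^j$ for the same string based at position $j$. The $w^j$ form the \textbf{orbit} of $w$. A string has no reflection symmetry, since a reflection would reverse an arrow or exchange the sides of a position. So $w^j=w^l$ with $j\neq l$ happens only when $w$ is \textbf{periodic}, that is, two-sided infinite and invariant under a translation, and then its period divides $j-l$.

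If $c$ is a finite sequence of symbols starting at a specified side, let $[c]$ be the set of $w\in\Omega$ whose sequence at that side begins with $c$. The \textbf{cylinders} $[c_+]\cap[c_-]$ form a countable basis of clopen sets for a compact Hausdorff topology on $\Omega$. For a letter $x$, moving the base along $x$ is a homeomorphism $[x]\to[x^{-1}]$, which we write as $w\mapsto xw$.

Suppose $u,v\in\Omega$ have the same base vertex. Their \textbf{overlap} is their largest common substring containing the base. We write $u\leq v$ if $u_+\leq v_+$ and $u_-\leq v_-$ lexicographically. We write $u\prec v$ if $u\leq v$ and the overlap is finite. Note that $u\prec u$ when $u$ is finite.

The relation $u\prec v$ depends only on the overlap and on the symbols of $u$ and $v$ at its two outer sides. We call a clopen neighbourhood of $u$ (or of $v$) \textbf{small} for the pair $u\prec v$ if all its elements agree with $u$ (or with $v$) on these data.

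\begin{lemma}\label{order}
\begin{enumerate}
\item If $u\prec w\prec v$ then $u\prec v$, and the overlap of $u$ and $v$ is the intersection of their overlaps with $w$.
\item Suppose $u$ is finite or periodic and has infinite overlap with $w$. Then $u$ is periodic and lies in the closure of the orbit of $w$. If $w$ is periodic too then $u=w$.
\item Every non-empty cylinder has the form $\{w\mid u\leq w\leq v\}$ with $u,v$ finite.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) is a property of lexicographic orders. For (2), move the base along the overlap by multiples of the period of $u$. For (3), take the finite string defining the cylinder. At each end not marked $\ast$, continue outwards by as many arrows as possible and then stop. This gives $u$, and using inverse arrows gives $v$. Both are finite because $A$ is finite-dimensional.
\end{proof}

The string module $M(w)$ has a basis $(z_j)$ indexed by the positions of $w$. An arrow $a$ sends $z_j$ to $z_l$ if there is an edge $j\to l$ labelled $a$, and to zero otherwise. The same rule makes $\overline{M}(w)=\prod_j kz_j$ a module. If $w$ is periodic, translation by the period makes $M(w)$ a module over $k[t,t^{-1}]$. The \textbf{band modules} are the modules $B(w,V)=M(w)\otimes_{k[t,t^{-1}]}V$, where $V$ is an arbitrary $k[t,t^{-1}]$-module. By \cite{BR}, every finite-dimensional $A$-module is a direct sum of string and band modules.

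\section{Split modules}\label{split}

Let $R$ be the algebra of locally constant functions $\Omega\to k$. We write $1_U$ for the characteristic function of a clopen set $U$.

\begin{definition}
A \textbf{split module} is an $A$-module $L$ together with a $k$-linear action of $R$ such that
\begin{enumerate}
\item the characteristic function of the set of strings based at a vertex acts as the idempotent of that vertex;
\item each arrow $a$ kills $(1-1_{[a]})L$ and restricts to a bijection $T_a:1_{[a]}L\to 1_{[a^{-1}]}L$;
\item $T_a1_U=1_{aU}T_a$ for every clopen $U\subseteq[a]$.
\end{enumerate}
\end{definition}

Put $T_{a^{-1}}=T_a^{-1}$. Split modules are the modules over a ring generated by $R$ and the $T_x$, and restriction of scalars to $A$ is an interpretation functor. If all elements of a clopen set $U$ agree between the base and position $j$, we put $U^j=\{w^j\mid w\in U\}$. Composing the $T_x$ along this segment gives a bijection $T^j:1_UL\to 1_{U^j}L$, whose inverse we denote by $T^{-j}$.

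The \textbf{support} $\Sigma(L)$ is the set of $w$ such that $1_UL\neq0$ for all clopen $U\ni w$. It is closed and is a union of orbits. By compactness, $1_UL=0$ whenever $U$ misses $\Sigma(L)$.

The modules $M(w)$ and $\overline{M}(w)$ are split, with $1_U$ retaining the coordinates $j$ for which $w^j\in U$. So are the band modules. If $\Sigma(L)$ is finite then $L=\bigoplus_{u\in\Sigma(L)}L_u$, where $R$ acts on $L_u$ by evaluation at $u$. In particular, a split module supported on one periodic orbit, of period $d$, is a band module, with $V=L_u$ and $t$ acting as $T^d$.

We regard every finite-dimensional module $X$ as split by choosing a decomposition into string and band modules. Then $\Sigma(X)$ is a finite set of finite or periodic strings.

The inductive step in the next proof is a version of the reductions used to classify finite-dimensional modules in \cite{GP} and \cite{NR}. For an infinite-dimensional module the process need not stabilise, and the ultrapower takes the place of its limit.

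\begin{theorem}\label{splitting}
Every $A$-module has an ultrapower which can be made into a split module.
\end{theorem}
\begin{proof}
In this proof a \emph{word} is a finite sequence of letters, written from left to right, which obeys the condition on sides and may have $\ast$ added at either or both ends. The ideal $I$ is ignored. Each vertex has two mutually inverse empty words, according to which side faces left. The length $|w|$ counts letters and stars, and an end without a star is \emph{open}. As for strings, $w\neq w^{-1}$.

If the left end of $w$ is open, there are at most three words $xw$ obtained by adding a letter or star on the left. We order them by the symbol read outwards from $w$. Given spaces $E_{xw}$, an automorphism $g$ of $\bigoplus_xE_{xw}$ is \emph{unitriangular} if $g-1$ maps each summand into the sum of the strictly larger ones.

An \emph{$n$-splitting} of a module $N=\bigoplus_iN_i$ consists of vector spaces $E_w=E_{w^{-1}}$ for $|w|\leq n$, with $E_w=N_i$ for the empty words at $i$, and isomorphisms
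\[\lambda_w:\bigoplus_xE_{xw}\to E_w\]
for the words with $|w|<n$ and open left end. Write $\rho_w=\lambda_{w^{-1}}:\bigoplus_yE_{wy}\to E_w$. We impose two conditions.
\begin{enumerate}
\item[(a)] An arrow $a:i\to j$ acts as the projection $N_i\to E_a$ given by the decomposition at its starting side, followed by the inclusion $E_a\to N_j$ given by the decomposition at its ending side.
\item[(b)] If both ends of $u$ are open and $|u|\leq n-2$ then
\[\lambda_u\circ\bigoplus_x\rho_{xu}=\rho_u\circ\bigoplus_y\lambda_{uy}\]
as maps $\bigoplus_{x,y}E_{xuy}\to E_u$.
\end{enumerate}
The equations (b) for $u$ and for $u^{-1}$ are the same.

A $1$-splitting exists. Put $E_a=\im a$. At a side where $a$ ends and $b$ starts, split the flag $\im a\subseteq\ker b\subseteq N_i$, treating a missing arrow as zero.

\medskip
\emph{Claim. In an $n$-splitting, one map $\lambda_w$ with $|w|=n-1$ may be replaced by $\lambda_wg$, for any unitriangular $g$, at the cost of changing only maps $\lambda_u$ with $|u|<n-1$.}

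Suppose $w=uy$. Let $G$ be the automorphism of $\bigoplus_{x,y'}E_{xuy'}$ which is $g$ for $y'=y$ and the identity otherwise, and let $P=\bigoplus_x\rho_{xu}$. Since $u\neq u^{-1}$, neither $P$ nor $\rho_u$ involves $\lambda_{uy}$ or $\lambda_u$. So equation (b) for $u$ is restored by replacing $\lambda_u$ with $\lambda_uPGP^{-1}$. As $P$ respects the grading by $x$, the map $PGP^{-1}$ is unitriangular.

The only other equation (b) involving $\lambda_u$ is the one for the next shorter prefix of $w$. So we may repeat this step until we reach an empty word. A unitriangular change there affects neither the inclusion of the summand belonging to an incoming arrow nor the projection onto the summand belonging to an outgoing arrow. Hence (a) still holds, and the claim follows.

\medskip
Now suppose we have an $n$-splitting. Consider in turn each pair $\{u,u^{-1}\}$ of words of length $n-1$ with both ends open. The maps $\lambda_u$ and $\rho_u$ define two finite flags in $E_u$, by summing the summands with symbol at least a given one. Two finite flags in a vector space have a common splitting $E_u=\bigoplus_{x,y}W_{xy}$, and any two splittings of one flag differ by a unitriangular map. By the claim we may therefore assume
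\[\lambda_u(E_{xu})=\bigoplus_yW_{xy},\qquad \rho_u(E_{uy})=\bigoplus_xW_{xy}.\]
Once this has been arranged for all pairs, put $E_{xuy}=W_{xy}$. Define $\lambda_{uy}$ and $\rho_{xu}$ by restricting $\rho_u^{-1}$ and $\lambda_u^{-1}$. Every word of length $n+1$ is uniquely of the form $xuy$, so we obtain an $(n+1)$-splitting.

Thus $N$ has an $n$-splitting for each $n$. Their ultraproduct over a non-principal ultrafilter on $\N$ gives, on an ultrapower $L$ of $N$, data satisfying (a) and (b) for words of all lengths.

Let $p$ be a position in a word $w$. Deleting letters and stars from the ends of $w$ until only $p$ remains yields an inclusion $\iota_{w,p}:E_w\to L$ and a projection $\pi_{w,p}:L\to E_w$. By (b) these are independent of the order of deletion. If $p\to q$ is an edge of $w$ labelled $a$, then (a) gives
\[a\iota_{w,p}=\iota_{w,q},\qquad \pi_{w,q}a=\pi_{w,p}.\]
In particular $E_w=0$ if $w$ contains a path in $I$ or the inverse of one. When an open end of $w$ is extended in all possible ways, the idempotent $\iota_{w,p}\pi_{w,p}$ is the orthogonal sum of the resulting idempotents. So assigning it to the cylinder defined by $(w,p)$ gives an action of $R$. By (a) and the displayed equations, $L$ is split.
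\end{proof}

\section{Maps which factor through split modules}\label{maps}

\begin{lemma}\label{slide}
Let $h:L\to L'$ be an $A$-linear map between split modules.
\begin{enumerate}
\item If $x$ is a letter and $e\in 1_{[x]}L$ then $T_x1_{[x]}h(e)=1_{[x^{-1}]}h(T_xe)$.
\item If $u\not\leq v$ then $1_{U'}h1_U=0$ for some clopen sets $U\ni u$ and $U'\ni v$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) For an arrow $x=a$ this follows from $ah=ha$. For $x=a^{-1}$ write $e=ae'$ with $e'\in1_{[a]}L$ and apply $T_a^{-1}$ to the equation for $a$ and $e'$.

(2) We may assume that the base vertices agree. Then $u\in[cx]$ and $v\in[cy]$ for some sequence of letters $c$ and symbols $x>y$. We show that $1_{[cy]}h1_{[cx]}=0$. By (1) and induction we may assume that $c$ is empty. If $x=a^{-1}$ then $h(1_{[x]}L)=h(aL)\subseteq aL'=1_{[x]}L'$. Otherwise $x=\ast$ and $y$ is an arrow $b$. Then $b$ kills $1_{[x]}L$, so $h(1_{[x]}L)\subseteq\ker b=(1-1_{[y]})L'$.
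\end{proof}

The next lemma extends the graph maps of \cite{CB} and \cite{KrauseMaps} to split modules.

\begin{lemma}\label{graph}
Let $u\prec v$ have overlap $O$, and let $U\ni u$ and $U'\ni v$ be small. For split modules $L,L'$ and any $k$-linear map $\gamma:1_UL\to1_{U'}L'$, the \textbf{graph map}
\[f_\gamma=\sum_{j\in O}T^j\gamma T^{-j}1_{U^j}:L\to L'\]
is $A$-linear.
\end{lemma}
\begin{proof}
At an outer side of $O$, the symbol of $v$ is not an arrow and the symbol of $u$ is not an inverse arrow. Hence, for an arrow $a$, both $af_\gamma$ and $f_\gamma a$ equal the sum of the maps $T^l\gamma T^{-j}1_{U^j}$ over the edges $j\to l$ of $O$ labelled $a$.
\end{proof}

For the rest of this section $X$ and $Y$ are finite-dimensional. If $u\in\Sigma(X)$, $v\in\Sigma(Y)$ and $u\prec v$, then every $\gamma\in\Hom_k(X_u,Y_v)$ gives a graph map $f_\gamma:X\to Y$. For $S\subseteq\Omega$, let $I_S(X,Y)$ be the span of those $f_\gamma$ for which $u\prec w\prec v$ for some $w\in S$. If $S$ is the orbit of $w$ we write $I_w(X,Y)$. The \textbf{blocks} of a map $f:X\to Y$ are its components $f_{vu}:X_u\to Y_v$.

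\begin{lemma}\label{blocks}
Let $f\in\Hom(X,Y)$ and suppose that $u\prec v$ whenever $f_{vu}\neq0$. Then $f$ is a sum of graph maps $f_\gamma$ where each $\gamma$ is a non-zero block of $f$.
\end{lemma}
\begin{proof}
Let $\gamma=f_{vu}\neq0$ and let $O$ be the overlap of $u$ and $v$. The pairs $(u^j,v^j)$, $j\in O$, are distinct because the finite string $O$ has no symmetry. By \ref{slide}(1) the corresponding blocks of $f$ are $T^j\gamma T^{-j}$. Subtracting $f_\gamma$ removes these blocks and leaves the others unchanged.
\end{proof}

\begin{proposition}\label{factor}
Let $L$ be a split module with support $\Sigma$.
\begin{enumerate}
\item If $f\in[L](X,Y)$ and $f_{vu}\neq0$, then $u\leq w\leq v$ for some $w\in\Sigma$.
\item If no periodic element of $\Sigma$ lies in $\Sigma(X)\cup\Sigma(Y)$, then $[L](X,Y)\subseteq I_\Sigma(X,Y)$.
\item If $w\in\Sigma$ is not both periodic and isolated in $\Sigma$, then $I_w(X,Y)\subseteq[L](X,Y)$.
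\end{enumerate}
\end{proposition}
\begin{proof}
(1) We may assume $f=gh$ with $h:X\to L$ and $g:L\to Y$. Write $g_v$ for the component of $g$ in $Y_v$. Suppose there is no such $w$. By \ref{slide}(2), each element of $\Omega$ has a clopen neighbourhood $U$ for which $1_UL=0$, or $1_Uh(X_u)=0$, or $g_v1_U=0$. Partitioning $\Omega$ into finitely many such sets shows that $f_{vu}=0$.

(2) By \ref{order}(2), the string $w$ found in (1) satisfies $u\prec w\prec v$. Now apply \ref{blocks}.

(3) The hypothesis holds for the whole orbit of $w$. So it suffices to treat $f_\gamma$ where $u\prec w\prec v$ and $\gamma=\beta\alpha$, with $\alpha\in X_u^*$ and $\beta\in Y_v$. Let $O$ and $O'$ be the overlaps of $w$ with $u$ and $v$.

Only finitely many elements of $\Omega$ have period below a given bound. So, after replacing $w$ by a nearby element of $\Sigma$ if it is periodic, we may assume that the $w^j$ for $j\in O\cup O'$ are distinct. Choose $U\ni w$, small for both pairs, such that the sets $U^j$ for $j\in O\cup O'$ are disjoint. Take $e\in1_UL$ and $\eta\in(1_UL)^*$ with $\eta(e)=1$. Lemma \ref{graph} gives maps
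\[h=f_{e\alpha}:X\to L,\qquad g=f_{\beta\eta}:L\to Y.\]
Since $\eta T^{-l}1_{U^l}T^je$ is $1$ for $j=l$ and $0$ otherwise, \ref{order}(1) gives $gh=f_{\beta\alpha}$.
\end{proof}

\begin{cor}\label{support}
Let $L$ and $L_i$, $i\in J$, be split modules with $L\in\gen{L_i\mid i\in J}$. Then $\Sigma(L)$ lies in the closure of $\bigcup_i\Sigma(L_i)$.
\end{cor}
\begin{proof}
Take a non-empty cylinder which misses every $\Sigma(L_i)$, and write it as $\{w\mid u\leq w\leq v\}$ with $u,v$ finite. Let $X=M(u)$ and $Y=M(v)$. By \ref{factor}(1) and \ref{test}(2), $f_{vu}=0$ for all $f\in[L](X,Y)$.

Suppose the cylinder contains some $w\in\Sigma(L)$. Then $u\prec w\prec v$. Define $h$ and $g$ as in the last proof, using any $U\ni w$ which is small for both pairs and identifying $X_u$ and $Y_v$ with $k$. The $u^j$ are distinct, as are the $v^j$. Hence $(gh)_{vu}=\eta(e)=1$, a contradiction.
\end{proof}

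So for any $A$-module $N$ we may define $\Sigma(N)$ to be the support of a split ultrapower of $N$. It depends only on $\gen{N}$.

\section{Ziegler closures of points}\label{closures}

Let $w$ be a non-periodic string. A \textbf{tail} of $w$ is an infinite overlap of some $w^j$ with a periodic $\nu\in\Omega$. A tail is a half-line, there is at most one in each direction, and at its end the symbols of $w$ and $\nu$ differ. So exactly one of $w^j\leq\nu$ and $\nu\leq w^j$ holds. In the first case the tail is \textbf{expanding}.

Following Ringel \cite{Ringel}, let $C(w)\subseteq\overline{M}(w)$ consist of the vectors with only finitely many non-zero coordinates outside the expanding tails. The two kinds of tail play the roles taken in \cite{Tubes} by inverse limits along corays and direct limits along rays. If $w$ is periodic, let $C(w)=B(w,k((t)))$. In all cases $C(w)$ is a split module between $M(w)$ and $\overline{M}(w)$, and its support is the closure of the orbit of $w$.

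\begin{proposition}\label{ideal}
For all $w\in\Omega$ and all finite-dimensional $X,Y$,
\[[C(w)](X,Y)=I_w(X,Y).\]
\end{proposition}
\begin{proof}
For the inclusion $\supseteq$, construct $h$ and $g$ as in the proof of \ref{factor}(3), with $e=z_0$ and $\eta$ the coordinate at $0$. Then $\eta T^{-l}1_{U^l}$ is the coordinate at $l$ and $T^je=z_j$. So $gh=f_{\beta\alpha}$, with no need for the $U^j$ to be disjoint.

For the other inclusion, take $h:X\to C(w)$ and $g:C(w)\to Y$. Let $u\in\Sigma(X)$ and $v\in\Sigma(Y)$ be such that $u\prec w^j\prec v$ holds for no $j$. By \ref{blocks}, it is enough to show that $g_vh(X_u)=0$.

First let $w$ be periodic. If $g_vh(X_u)\neq0$ then, for some $\nu$ in the orbit of $w$, the components $X_u\to C(w)_\nu$ and $C(w)_\nu\to Y_v$ are non-zero. So $u\leq\nu\leq v$. By \ref{order}(2) and the choice of $u$ and $v$, either $u=\nu$ or $\nu=v$. By \ref{slide}(1) the corresponding component is $k[t,t^{-1}]$-linear. But $k((t))$ is torsion-free and divisible, so it has no non-zero maps to or from a finite-dimensional module.

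Now let $w$ be non-periodic. We make two observations.

\smallskip
(i) \emph{The $j$th coordinate vanishes on $h(X_u)$ unless $u\prec w^j$.}

Suppose it does not vanish. By \ref{slide}(2), $u\leq w^j$. If the overlap is infinite, it is a non-expanding tail, and by \ref{slide}(1) every coordinate along it is non-zero on $h(X)$. This is impossible since $h(X)$ is a finite-dimensional subspace of $C(w)$.

\smallskip
(ii) \emph{Suppose the overlap of $w^j$ and $v$ is an expanding tail of period $d$, running in the positive direction. Then $g_v$ kills every vector supported on $\{j+nd\mid n\geq0\}$.}

Define $\theta:k[[t]]\to Y_v$ by $\theta(\sum c_nt^n)=g_v(\sum c_nz_{j+nd})$. By \ref{slide}(1), $\theta(ts)=T^d\theta(s)$. Let $p$ be the characteristic polynomial of $T^d$ on $Y_v$. Then $\theta$ kills $p(t)k[[t]]$. As $T^d$ is invertible, $p(0)\neq0$, and so $\theta=0$.

\smallskip
Let $x\in X_u$. By (i), the $j$th coordinate of $h(x)$ is zero whenever $w^j\prec v$. Split the coordinates of $h(x)$ into finitely many single positions and finitely many progressions $\{j+nd\mid n\geq0\}$, where each progression runs along an expanding tail of period $d$. The progressions may start as far out as we please.

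Consider a single position $j$ with non-zero coordinate. If $w^j\not\leq v$ then $g_v(z_j)=0$ by \ref{slide}(2). If $w^j\leq v$ then their overlap is infinite, hence an expanding tail, and $g_v(z_j)=0$ by (ii).

Consider the part $y$ of $h(x)$ on a progression, and let $\nu=\lim_nw^{j+nd}$, which is periodic. If $\nu\not\leq v$ then $g_v(y)=0$ by \ref{slide}(2), provided $j$ is far enough out. If $\nu\prec v$ then, with the same proviso, $w^{j+nd}\prec v$ for all $n$, so $y=0$. In the remaining case $\nu=v$ by \ref{order}(2), and $g_v(y)=0$ by (ii). Thus $g_vh(x)=0$.
\end{proof}

\begin{theorem}\label{main}
Let $N$ be an indecomposable pure-injective module over a string algebra.
\begin{enumerate}
\item If $\Sigma(N)$ is a single periodic orbit, then $N$ is elementarily equivalent to a band module.
\item Otherwise $\Sigma(N)$ is the closure of the orbit of a non-periodic string $w$, and $\gen{N}=\gen{C(w)}$.
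\end{enumerate}
\end{theorem}
\begin{proof}
Let $L$ be a split ultrapower of $N$ and let $\Sigma=\Sigma(L)$. In case (1), $L$ is a band module. So suppose that $\Sigma$ is not a single periodic orbit, and put $\mcal{C}=\{C(w)\mid w\in\Sigma\}$. We first show that $\gen{N}=\gen{\mcal{C}}$.

Suppose that $\Sigma$ contains a periodic orbit $P$ of isolated elements. Choose a clopen $U$ with $U\cap\Sigma=P$. Then $1_U$ is an $A$-linear idempotent on $L$, so $L=L_1\oplus L_2$ with supports $P$ and $\Sigma\setminus P$. The point $N$ lies in $\gen{L_1}$ or $\gen{L_2}$, and either contradicts \ref{support}. So there is no such orbit. By \ref{factor}(3), \ref{ideal} and \ref{test}(2), we get $\mcal{C}\subseteq\gen{N}$.

For each periodic orbit $P\subseteq\Sigma$, let $\mcal{B}_P$ be the class of finite-dimensional band modules supported on $P$, and let $\mcal{B}$ be the union of these classes. Let $X,Y$ be finite-dimensional indecomposables. If one of them is in $\mcal{B}$ then $[\mcal{B}](X,Y)=\Hom(X,Y)$. If neither is, then $[L](X,Y)\subseteq[\mcal{C}](X,Y)$ by \ref{factor}(2) and \ref{ideal}. Hence $N\in\gen{\mcal{C}\cup\mcal{B}}$.

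Now take a pp-pair which is closed on $\mcal{C}$, and let $X,Y,\xi$ be as in \ref{test}(1). Then $\xi$ vanishes on $I_\Sigma(X,Y)$. Let $P_1,\dots,P_n$ be the periodic orbits in $\Sigma$ which meet $\Sigma(X)\cup\Sigma(Y)$, and let $\mcal{B}'$ be the union of the remaining classes $\mcal{B}_P$. By \ref{factor}(2), applied to each member of $\mcal{B}'$, the pair is closed on $\mcal{B}'$. Since $N$ is a point, it lies in $\gen{\mcal{C}\cup\mcal{B}'}$ or in some $\gen{\mcal{B}_{P_i}}$. The latter would give $\Sigma=P_i$ by \ref{support}. So the pair is closed on $N$. This proves $\gen{N}=\gen{\mcal{C}}$.

Suppose $\Sigma=\Sigma_1\cup\Sigma_2$, where each $\Sigma_i$ is a closed union of orbits. Then $N\in\gen{C(w)\mid w\in\Sigma_i}$ for some $i$, and $\Sigma=\Sigma_i$ by \ref{support}. It follows that the union of the orbits meeting a given non-empty open subset of $\Sigma$ is open and dense in $\Sigma$. By Baire's theorem some $w\in\Sigma$ has dense orbit, and this $w$ cannot be periodic. Each set $\{w'\mid u\prec w'\prec v\}$ is open, so $I_\Sigma=I_w$. Therefore $\gen{\mcal{C}}=\gen{C(w)}$.
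\end{proof}

\begin{cor}\label{generated}
Every definable subcategory of modules over a string algebra is generated by the modules $C(w)$ and the band modules which it contains.
\end{cor}

\begin{cor}
Let $N$ and $N'$ be points as in \ref{main}(2). Then $N'$ is in the Ziegler closure of $N$ if and only if $\Sigma(N')\subseteq\Sigma(N)$.
\end{cor}
\begin{proof}
Use \ref{support} and the equality $\gen{N}=\gen{\mcal{C}}$ proved above.
\end{proof}

\section{Virtual degenerations}\label{degenerations}

In this section $k$ is algebraically closed. For modules $M,M'$ of the same finite dimension, write $M\leq_{\hom}M'$ if $\dim\Hom(M,N)\leq\dim\Hom(M',N)$ for all finite-dimensional $N$. One says that $M$ \textbf{degenerates} to $M'$ if $M'$ lies in the closure of the orbit of $M$ in the module variety. It \textbf{virtually degenerates} to $M'$ if $M\oplus Z$ degenerates to $M'\oplus Z$ for some finite-dimensional $Z$. This implies $M\leq_{\hom}M'$.

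The modules below are modelled on Carlson's example over $k[a,b]/(a^2,b^2)$, recorded in \cite{Riedtmann}, which is a virtual degeneration.

\begin{theorem}\label{virtual}
Let $\Lambda=k\langle a,b\rangle/(a^2,b^2,abab-baba)$, $M=\Lambda$ and $M'=\Lambda/\Lambda a\oplus\Lambda/\Lambda b$. Then $M\leq_{\hom}M'$, but $M^r$ virtually degenerates to $(M')^r$ if and only if $r$ is even.
\end{theorem}
\begin{proof}
Both modules have dimension $8$. For finite-dimensional $N$,
\[\delta(N):=\dim\Hom(M',N)-\dim\Hom(M,N)=\dim N-\rk a-\rk b,\]
where the ranks are taken on $N$. This is non-negative because $a^2=b^2=0$. Since $\Lambda a\cong\Lambda/\Lambda a$, the module $\Lambda$ degenerates to $(\Lambda/\Lambda a)^2$, and likewise to $(\Lambda/\Lambda b)^2$. So $M^2$ degenerates to $(M')^2$.

Suppose $M^r\oplus Z$ degenerates to $(M')^r\oplus Z$. By Zwara's theorem \cite{Zwara} there is an exact sequence of finite-dimensional modules
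\[0\to K\to K\oplus M^r\oplus Z\to(M')^r\oplus Z\to0.\]
The cokernel of $\Hom(K\oplus M^r\oplus Z,-)\to\Hom(K,-)$ is a finitely presented functor, so it is given by a pp-pair $\phi/\psi$. This pair satisfies $\dim\phi(N)/\psi(N)=r\delta(N)$.

Restrict the pair to modules over the quotient $A=k\langle a,b\rangle/(a^2,b^2,aba,bab)$, and take $A$-modules $X,Y$ and a form $\xi$ as in \ref{test}(1). The algebra $A$ is a string algebra. Its strings alternate between $a^{\pm1}$ and $b^{\pm1}$ and have no three consecutive equal exponents. Every finite string occurs in infinitely many periodic strings. Moreover $\delta$ is $1$ on finite string modules and $0$ on finite-dimensional band modules.

The pair is therefore closed on the direct sum of all finite-dimensional band modules. The support of this sum consists of all two-sided infinite strings and has no isolated element. By \ref{factor}(3), $\xi$ vanishes on $I_{w'}(X,Y)$ for every two-sided infinite $w'$.

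Choose a periodic $\nu\notin\Sigma(X)\cup\Sigma(Y)$ containing $ab^{-1}$. Choose $m$ such that no substring of $\nu$ with $m$ letters occurs in an element of $\Sigma(X)\cup\Sigma(Y)$. Let $c$ be a substring of $\nu$ with at least $3m$ letters which ends in $ab^{-1}$. Then $w=cac^{-1}$ is a finite string. By \ref{slide}(2) and \ref{blocks}, the spaces $\Hom(X,M(w))$ and $\Hom(M(w),Y)$ are spanned by graph maps. The overlap of each such map is an interval of positions of $w$.

Let $h$ and $g$ be such graph maps with $\xi(gh)\neq0$. Their intervals must meet. One of them contains an end of $w$, since otherwise $gh\in I_{w'}(X,Y)$ for a two-sided infinite extension $w'$ of $w$. By the choice of $m$, either both intervals meet the first $m$ positions, and so lie among the first $2m$, or the same holds at the other end.

Thus the matrix $(\xi(gh))$ consists of two diagonal blocks, one for each end, and zeros elsewhere. Read inwards from either end, $w$ begins with $c$, so the two blocks are equal. Hence the rank is even. By \ref{test}(1) this rank is $r\delta(M(w))=r$.
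\end{proof}

\section{Decidability for special biserial algebras}

In this section $k$ is an infinite recursive field with a splitting algorithm, for instance $\mathbb{Q}$ or a recursive algebraically closed field. We will use the following results.
\begin{enumerate}
\item By the Baur--Monk theorem, every sentence is equivalent, in the theory of modules, to a boolean combination of sentences $|\phi/\psi|\geq n$ \cite[Chapter 2]{MTM}. As $k$ is infinite, only $n=2$ is needed.
\item The theory of $k[t]$-modules is decidable; see \cite{EF} and \cite[Chapter 17]{MTM}. Adding the axiom that $t$ is bijective, so is the theory of $k[t,t^{-1}]$-modules.
\item The monadic second order theory of $(\N,<)$ is decidable \cite{Buchi}. Hence so is that of $(\Z,<)$.
\item If $\Lambda$ is special biserial, the sum $J$ of the socles of the non-uniserial indecomposable projective-injective summands of $\Lambda$ is an ideal, and $\Lambda/J$ is a string algebra \cite[Section II.1]{Erdmann}.
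\end{enumerate}

\begin{lemma}\label{automaton}
Let $A$ be a string algebra over $k$. There is an algorithm which, given pp-pairs $p_0,\dots,p_n$, decides whether there is a string $w$ such that $p_0$ is open and $p_1,\dots,p_n$ are closed on $C(w)$.
\end{lemma}
\begin{proof}
A free realisation can be read off from the matrix of a pp-formula. So we can compute data $X_i,Y_i,\xi_i$ for $p_i$ as in \ref{test}(1). By exhaustive search we find isomorphisms from $X_i$ and $Y_i$ to direct sums of string and band modules. We then compute the finite set $E_i$ of pairs $(u,v)\in\Sigma(X_i)\times\Sigma(Y_i)$ such that $u\prec v$ and $\xi_i(f_\gamma)\neq0$ for some linear $\gamma:(X_i)_u\to(Y_i)_v$. By \ref{ideal}, $p_i$ is open on $C(w)$ if and only if
\[u\prec w^j\prec v\quad\text{for some position }j\text{ and some }(u,v)\in E_i.\]

Encode a string by an interval in $\Z$, labelling each position by its vertex, the side which faces right, and its two symbols. This requires finitely many subsets of $\Z$, and being a string is a first order condition on them. The relation $u\prec w^j$ says that, on each side, either the two sequences of symbols are finite and equal, or they have a first difference and there the symbol of $u$ is smaller. As $u$ is a fixed finite or periodic string, this is a monadic second order condition on the labelling and $j$. The same holds for $w^j\prec v$. So the existence of $w$ is expressed by a monadic second order sentence about $(\Z,<)$, which we can write down and decide.
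\end{proof}

\begin{theorem}\label{decidable}
Let $\Lambda$ be a special biserial algebra over an infinite recursive field with a splitting algorithm. Then the theory of $\Lambda$-modules is decidable.
\end{theorem}
\begin{proof}
The theory is recursively axiomatised, so its consequences are recursively enumerable. It remains to enumerate the sentences which hold in some module.

Given a sentence, a search through proofs finds an equivalent disjunction of conjunctions of statements that certain pp-pairs are open or closed. Since pp-formulas commute with direct sums, the open pairs in a conjunction may be treated one at a time. So we need a procedure which, given $p_0,\dots,p_n$, halts exactly when some module opens $p_0$ and closes $p_1,\dots,p_n$. Call such a module a witness.

If there is a witness then there is one which is a point $N$. If $JN\neq0$, then some indecomposable projective-injective module maps to $N$ without killing its simple socle. This map is a split embedding, hence an isomorphism. There are finitely many such $N$, and we test them directly.

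Otherwise $N$ is a module over the string algebra $\Lambda/J$. Apply \ref{generated} to the definable subcategory of $\Lambda/J$-modules closing $p_1,\dots,p_n$. It shows that some $C(w)$ or some band module is a witness. The first possibility is decided by \ref{automaton}.

For the second, enumerate the periodic strings $w$. The arrows act on $B(w,V)$ by explicit matrices over $k[t,t^{-1}]$ which do not depend on $V$. So the condition that $B(w,V)$ is a witness is a first order sentence about $V$, and we can decide whether some $V$ satisfies it. We halt as soon as one does.
\end{proof}

\begin{cor}
The Gelfand--Ponomarev algebras $k[x,y]/(xy,x^m,y^n)$ have decidable theories of modules. If $k$ has characteristic $2$, so do the group algebras of the dihedral $2$-groups.
\end{cor}

Prest's conjecture for arbitrary tame algebras is not settled by these arguments. We finish with three more specific questions.

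\begin{question}
Do \ref{splitting} and \ref{main} have analogues for clannish algebras?
\end{question}

Our proof of \ref{splitting} uses that no word equals its inverse, and this fails in the presence of special loops.

\begin{question}
Does \ref{decidable} hold over finite fields?
\end{question}

Theorem \ref{main} holds over every field, but over a finite field one must also control the finite values of $|\phi/\psi|$.

\begin{question}
Suppose $M\leq_{\hom}M'$ over a special biserial algebra. Does $M^2$ virtually degenerate to $(M')^2$?
\end{question}

\end{document}
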